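\documentclass{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\title{A Bounded Defect Theorem for Matchings in Linear $3$-Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}
\maketitle

\begin{abstract}
Montgomery proved that every large Latin square has a partial transversal missing only one row. We show that a bounded defect needs much less than a Latin square: every $r$-regular linear $3$-graph on $n$ vertices has a matching that misses at most $(n/r)^{O(1)}$ vertices. Thus the defect is bounded by a constant whenever $r$ is proportional to $n$. More generally, a fractional matching of a linear $3$-graph with all weights at most $K/n$ can be rounded with additive loss $K^{O(1)}$. For linear $3$-graphs this proves, up to the exponent, conjectures of Aharoni, Kotlar and Ziv and of Aharoni, Berger, Kotlar and Ziv.
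\end{abstract}

\section{Introduction}

A regular bipartite graph of positive degree has a perfect matching. The subject of this paper is how nearly the same is true for $3$-uniform hypergraphs, or \emph{$3$-graphs}. We write $\nu(\cH)$ for the matching number of $\cH$. A $3$-graph is \emph{simple} if no edge is repeated, and \emph{linear} if any two vertices lie in at most one edge.

An $r$-regular tripartite $3$-graph with $n$ vertices in each class has $\nu \geq n/2$, and Haxell and Narins~\cite{HN} showed that equality can be approached only by using many repeated edges. They ended their paper with a conjecture of Aharoni, Kotlar and Ziv~\cite{AKZ}, that $\nu \geq n - n/r$ when there are no repeated edges, and with an asymmetric version of it from~\cite{ABKZ}. For simple $3$-graphs these statements are too strong. They contain Stein's conjecture, which was refuted in~\cite{PS}, and an example going back to Alon and Kim~\cite{AK} has $\nu = 2n/3$ (see Section~\ref{last}, and~\cite{QLS} for a recent proof of the Alon--Kim conjecture). What remains is the linear case, which is the one that concerns Latin squares.

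\begin{conj}[The linear case of the conjecture in~\cite{AKZ}] \label{conj:akz}
An $r$-regular linear tripartite $3$-graph with $n$ vertices in each class has a matching of size at least $n - n/r$.
\end{conj}

These $3$-graphs are the partial Latin squares in which every row, column and symbol is used $r$ times, called $r$-plexes in~\cite{wanless}. For $r = n$ the conjecture says that a Latin square has a partial transversal of size $n - 1$. Hatami and Shor~\cite{HS} obtained $n - O(\log^2 n)$, and Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} obtained $n - O(\log n/\log\log n)$, before the following was proved.

\begin{thm}[Montgomery~\cite{montgomery}] \label{thm:montgomery}
For large $n$, every Latin square of order $n$ has a partial transversal of size $n - 1$, and every Steiner triple system of order $n$ has a matching missing at most $4$ vertices.
\end{thm}

The methods of~\cite{KPSY, montgomery} require the pairs covered by edges to form a complete or pseudorandom graph. For an arbitrary $r$-regular linear $3$-graph on $n$ vertices, the best bound we know of is that of Alon, Kim and Spencer~\cite{AKS}, whose matching misses $O(n r^{-1/2}\log^{3/2} r)$ vertices. (The improvement in~\cite{KKMO} is for uniformity at least $4$.) When $r$ is proportional to $n$ this exceeds $\sqrt{n}$, while Conjecture~\ref{conj:akz} predicts a constant. Our main result gives a constant.

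\begin{thm} \label{main}
There is an absolute constant $C_0$ such that every $r$-regular linear $3$-graph on $n$ vertices, with $r \geq 1$, has a matching that misses at most $(n/r)^{C_0}$ vertices.
\end{thm}

Regularity is needed only to supply a fractional matching with small weights. A \emph{fractional matching} is an assignment of weights $x_e \geq 0$ to the edges such that the \emph{load} $\sum_{e \ni v} x_e$ of each vertex $v$ is at most $1$. It is \emph{perfect} if every load equals $1$.

\begin{thm} \label{main2}
There is an absolute constant $C_0$ with the following property. Let $K \geq 2$, and let $x$ be a fractional matching of a linear $3$-graph $\cH$ on $n$ vertices, with $x_e \leq K/n$ for all $e$. Then
\[
	\nu(\cH) \geq \sum_e x_e - K^{C_0}.
\]
\end{thm}

Theorem~\ref{main2} also applies to the asymmetric conjecture of~\cite{ABKZ}. Give weight $1/r$ to $r$ edges at each vertex of $A$ to obtain the following.

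\begin{cor}
Let $\cH$ be a linear tripartite $3$-graph on $n$ vertices, with a nonempty vertex class $A$. If the degrees in $A$ are at least $r \geq 1$ and all other degrees are at most $r$, then $\nu(\cH) \geq \abs{A} - (n/r)^{C_0}$.
\end{cor}

We do not prove Conjecture~\ref{conj:akz} itself, which has exponent $1$. Our exponent is large, so the theorems have content only when $r \geq n^{1 - 1/C_0}$. They recover Theorem~\ref{thm:montgomery} up to an additive constant, by a proof that uses neither absorption nor any algebraic structure.

As in~\cite{KPSY}, we start from a nearly perfect matching with a random part and improve it by switchings. Call the uncovered vertices \emph{holes}. If two holes lie in an edge, we may add that edge and remove the matching edge at its third vertex, which creates two new holes. Repeating this move lets a \emph{bounded} number of holes perform a long random walk, similar to Kac's model of colliding particles~\cite{kac}. After about $\log n$ moves each, the holes can be in so many positions that some of them can be covered. For this to continue, the holes must stay evenly spread. That is automatic in a Latin square, but in general it has to be enforced, and a small set of edges may be responsible for it.

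Section~\ref{tool} collects our tools. In Section~\ref{sens} we deal with the sensitive edges just mentioned, and define a norm that measures how unevenly the holes are spread. In Section~\ref{switch} we deduce the theorems from a lemma on random switchings, which is proved in Section~\ref{random}. Section~\ref{last} contains constructions that limit possible improvements, and some open problems.

\section{Tools} \label{tool}

The initial matching comes from the following special case ($3$-graphs, $\delta = 1/2$) of a theorem of Ehard, Glock and Joos~\cite[Theorem 1.2]{EGJ}.

\begin{thm} \label{thm:egj}
Let $\Delta$ be large, and let $\cG$ be a linear $3$-graph of maximum degree at most $\Delta$, with between $3\Delta^{3/2}$ and $\Delta^3$ edges. Given at most $\Delta$ functions $\omega : E(\cG) \to [1, 3]$, there is a matching $M$ such that each of them satisfies
\[
	\sum_{e \in M} \omega(e) = (1 \pm \Delta^{-1/900})\,\Delta^{-1}\sum_{e \in E(\cG)} \omega(e).
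\]
\end{thm}

Throughout, $C$ denotes an absolute constant whose value may change from line to line. We use the inequalities of Chernoff, Hoeffding, McDiarmid and Berry--Esseen without further reference. Recall that a finite-dimensional normed space has an \emph{Auerbach basis}: a basis of unit vectors in which the coordinates of any vector are bounded by its norm.

The idea of the next lemma appears in~\cite{HLO}.

\begin{lem} \label{lem:hull}
Let $X$ be a sum of independent random vectors in $[-4, 4]^D$, and let $0 < \tau < 1$. Take at least $CD/\tau^2$ independent copies of $X$. With probability at least $0.9$, some convex combination of them, with all coefficients at most $\tau$, differs from $\E X$ by at most $100$ in each coordinate.
\end{lem}

\begin{proof}
If $\norm{\xi}_1 = 1$ then $\Prb(\xi \cdot X \geq \xi \cdot \E X - 100) \geq 1/3$. This follows from Chebyshev's inequality if $\xi \cdot X$ has standard deviation less than $50$, and from the Berry--Esseen inequality otherwise. By the $\varepsilon$-net theorem~\cite{HW}, a group of $C(D + \log(1/\tau))$ copies meets every halfspace of probability at least $1/3$, except with probability $\tau/20$. By separation, the convex hull of such a group contains a point within $\ell_\infty$-distance $100$ of $\E X$. Now average over $\lceil 1/\tau \rceil$ groups.
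\end{proof}

Our last tool turns independent samples into dependent ones with little waste.

\begin{lem} \label{lem:select}
Let $(X, Y)$ be a finitely supported random pair with $\Prb(Y = y \mid X = x) \leq K\,\Prb(Y = y)$ for all $x, y$, where $K \geq 2$. Let $m \geq K^C$. From $m$ copies of $X$ and $m$ copies of $Y$, all independent, a randomized rule can select $\lfloor (1 - 10^{-4})m \rfloor$ disjoint pairs whose joint law is within total variation distance $1/m$ of that of independent copies of $(X, Y)$.
\end{lem}

\begin{proof}
Let $h(x, y) \leq K$ be the density of $(X, Y)$ relative to the product of its marginals. Put $b = \lfloor \sqrt{m} \rfloor$ and $\zeta = 10^{-4}/2$. Keep a buffer $Y_1, \dots, Y_b$, and examine $m - b$ copies of $X$ in turn. Pair the current copy with $Y_j$ with probability $h(X, Y_j)/((1 + \zeta)b)$, and in that case replace $Y_j$ by an unused copy of $Y$. With the remaining probability discard $X$.

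If these probabilities never summed to more than $1$, each step would output a copy of $(X, Y)$ with probability $1/(1 + \zeta)$, and would leave a buffer of independent copies of $Y$, independent of the output. By Hoeffding's inequality the sum exceeds $1$ with probability at most $\exp(-2\zeta^2 b/K^2)$. Rescaling the probabilities when it does changes the law of a step by at most $2K$ times this amount. The number of outputs is large enough by Chernoff's inequality.
\end{proof}

\section{Sensitive Edges} \label{sens}

Both main theorems follow from the case of a perfect fractional matching.

\begin{thm} \label{thm:perfect}
Let $K \geq 2$. If a linear $3$-graph $\cH$ on $n$ vertices has a perfect fractional matching $x$ with $x_e \leq K/n$ for all $e$, then it has a matching that misses at most $K^{O(1)}$ vertices.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{main2} from Theorem~\ref{thm:perfect}]
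For Theorem~\ref{main}, take $x_e = 1/r$ and $K = n/r > 2$.

For Theorem~\ref{main2}, scale $x$ down so that its total weight is $k = \lfloor \sum x_e \rfloor$, and add $2n + 3k$ isolated vertices. Call these $3n + 3k \leq 4n$ vertices \emph{old}. Their slacks $\sigma_v = 1 - \sum_{e \ni v} x_e$ sum to $3n$. Take three new copies $Z_0, Z_1, Z_2$ of $\mathbb{Z}_{3n}$, and give the old vertices distinct labels $(i_v, d_v) \in \{1, 2\} \times \mathbb{Z}_{3n}$. For each old $v$ and each $z \in Z_0$, add an edge of weight $\sigma_v/3n$ through $v$, $z$ and the element $z + d_v$ of $Z_{i_v}$.

Now the old vertices and those of $Z_0$ have load $1$, and the load is constant on each of $Z_1$ and $Z_2$. Raise it to $1$ there by placing a uniformly weighted Latin square of order $n$ on each of these two sets. The resulting $3$-graph is linear and has at most $13n$ vertices. In any matching, at most $3n$ old vertices are covered by new edges. So a matching missing $u$ vertices contains at least $k - u/3$ edges of $\cH$.
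\end{proof}

From now until the end of Section~\ref{random} we fix $\cH$ and $x$ as in Theorem~\ref{thm:perfect}, and discard the edges of weight $0$. Let $\gamma > 0$ be a sufficiently small absolute constant, on which the constants $C$ will not depend. Put
\[
	\Lambda = n^\gamma, \quad \delta = \Lambda^{-1/3}, \quad \theta = \Lambda^{-1/4}, \quad \rho = n^{-10}, \quad \eta = \frac{1}{100K}, \quad d = \frac{K}{\eta^2}.
\]
We write $\poly$ for any quantity bounded by a power of $K$ whose exponent depends only on $\gamma$. The theorem is trivial unless $n$ exceeds a large power of $K$. We may therefore assume that $\log n$, and each of the finitely many $\poly$ quantities below, is at most $\Lambda^{1/1000}$.

We need some notation for a subhypergraph $\cG$ of $\cH$ with at least $0.9n$ vertices, in which every load $\ell_v$ is at least $0.9$. A \emph{random edge} of $\cG$ is chosen with probability proportional to $x_e$, and its vertices are ordered at random. Each of its vertices has law $\pi$, where $\pi(v)$ is proportional to $\ell_v$. A \emph{random edge through $v$} is a random edge conditioned to have first vertex $v$. We denote the two expectations by $\E$ and $\E_v$. Norms $\norm{\cdot}_1$, $\norm{\cdot}_2$ and inner products are taken with respect to $\pi$ for vertex functions, and with respect to a random edge for edge functions. Densities are relative to $\pi$ or its powers.

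Let $P(u, v)$ be the probability that $v$ is the second vertex of a random edge through $u$. By linearity, $p(u, v) = P(u, v)/\pi(v) \leq K$. Hence the self-adjoint operator $P$ satisfies $\operatorname{tr} P^2 \leq K$ and $\norm{Py}_\infty \leq \sqrt{K}\norm{y}_2$. For a vertex function $y$ let $y^+(e) = \sum_{v \in e} y(v)$. With $L = I + 2P$ we have
\[
	\E_v\, y^+ = (Ly)(v), \qquad \E(y^+ z^+) = 3\langle y, Lz \rangle.
\]
Let $\cY$ be the span of the eigenfunctions of $P$ whose eigenvalues have absolute value at least $\eta$. Then $\dim \cY \leq d$, and
\begin{equation} \label{eq:flat}
	\norm{y}_\infty \leq \sqrt{d}\,\norm{y}_2 \leq d\norm{y}_1 \qquad (y \in \cY).
\end{equation}
Write $\cY = \cY_- \oplus \cY_1$, where $\cY_-$ corresponds to the eigenvalues of $L$ smaller than $\rho$. Let $\cY_0$ be the orthogonal complement of the constants in $\cY_1$, and let $\cF_i = \{y^+ : y \in \cY_i\}$ for $i = 0, 1$.

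A function in $\cF_1$ may be concentrated on very few edges. We first remove these edges, in the manner of outlier removal~\cite{DV}.

\begin{lem} \label{lem:peel}
There are a vertex set $Z$ and an edge set $B$, containing all edges that meet $Z$, with the following properties. Both $\abs{Z}$ and the weight $x(B)$ are at most $n\Lambda^{-1/2}$. The edges of $B$ put load at most $2\delta$ on each vertex outside $Z$. In the $3$-graph $\cG = \cH - Z - B$,
\begin{equation} \label{eq:lev}
	\norm{\varphi}_\infty \leq 4\Lambda\norm{\varphi}_1 \quad (\varphi \in \cF_1), \qquad \norm{y^+}_\infty \leq n^{-4}\norm{y}_2 \quad (y \in \cY_-).
\end{equation}
\end{lem}

\begin{proof}
We start with $\cG = \cH$ and $B_0 = \emptyset$. For the current $\cG$, let $Q(y) = \sum_e x_e y^+(e)^2$ and $N(y) = \sum_v \ell_v y(v)^2$. The eigenvalues $\mu_i$ of $Q$ relative to $N$ are those of $L$. Let $\cN \subseteq \cY$ be the span of the eigenfunctions with $\mu_i + \rho < 1/2$, and let $\Theta$ be the product of the numbers $2(\mu_i + \rho)$ over these eigenfunctions. Then $(2\rho)^d \leq \Theta \leq 1$. By interlacing, $\Theta$ is the minimum over all subspaces of the ratio of the determinants of $2(Q + \rho N)$ and $N$.

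Suppose that $y^+(e)^2 > (\Lambda/n)(Q + \rho N)(y)$ for some $y \in \cN$ and some edge $e$. Move $e$ from $\cG$ to $B_0$. Then move to $Z$ any vertex whose load from $B_0$ exceeds $\delta$, and delete its edges from $\cG$. Repeat for as long as possible. While $x(B_0) \leq n\Lambda^{-0.9}$ we have $\abs{Z} \leq n\Lambda^{-0.55}$. By linearity the edges meeting $Z$ then put load at most $K\abs{Z}/n \leq \delta$ on any other vertex, so our notation applies.

Let $w \leq 4$ be the weight deleted in a step, and estimate the new value of $\Theta$ by using the old space $\cN$. The determinant of $Q + \rho N$ is multiplied by at most $1 - x_e\Lambda/n$. By~\eqref{eq:flat}, the form $N$ retains a proportion $1 - 4wd/n$ of its value on $\cN$. Thus $\Theta$ is multiplied by at most $\exp((5wd^2 - x_e\Lambda)/n)$. It follows that $(2\rho)^d \leq \exp(2d^2 - x(B_0)\Lambda/n)$, so $x(B_0)$ never exceeds $n\Lambda^{-0.99}$. Let $B$ be the set of all deleted edges.

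The stopping condition gives the claim for $\cY_-$. It also gives $\norm{y^+}_\infty \leq \sqrt{\Lambda}\norm{y^+}_2$ for $y \in \cN \cap \cY_1$. If $y \in \cY$ is orthogonal to $\cN$, then $\norm{y^+}_2 \geq \norm{y}_2$, so $\norm{y^+}_\infty \leq 3\sqrt{d}\norm{y^+}_2$ by~\eqref{eq:flat}. Hence $\norm{\varphi}_\infty \leq 2\sqrt{\Lambda}\norm{\varphi}_2$ on $\cF_1$, and~\eqref{eq:lev} follows from $\norm{\varphi}_2^2 \leq \norm{\varphi}_\infty\norm{\varphi}_1$.
\end{proof}

All our notation now refers to this $\cG$. The edges of $B$ cannot simply be ignored, so we replace their weights by a matching that has almost the same effect on $\cY$.

\begin{lem} \label{lem:pay}
There is a matching $M_B \subseteq B$ that covers all but $\poly$ vertices of $Z$, such that $W = V(M_B) \setminus Z$ and $U_0 = V(\cG) \setminus W$ satisfy the following.
\begin{enumerate}
\item[(a)] $\abs{\sum_{v \in U_0} y(v) - \sum_{v \in V(\cG)} \ell_v y(v)} \leq \poly\,\norm{y}_\infty$ for all $y \in \cY$.
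\item[(b)] $\E_v[\abs{\varphi(f)};\ f - v \text{ meets } W] \leq \theta\,\E_v\abs{\varphi} + n^{-1/3}\norm{\varphi}_\infty$ for all $v \in V(\cG)$ and $\varphi \in \cF_1$, where $f$ is the random edge through $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Take an Auerbach basis $(y_i)$ of $\cY$ in the supremum norm, extended by $0$ on $Z$. Let $g(e)$ be the vector with coordinates $y_i^+(e)/3$ and $\abs{e \cap Z}/3$. Since $x$ is perfect, both (a) and the claim about $Z$ will follow if
\begin{equation} \label{eq:pay}
	\Big\| \sum_{e \in M_B} g(e) - \sum_{e \in B} x_e g(e) \Big\|_\infty \leq \poly.
\end{equation}

Call $e \in B$ \emph{private to $v$} if $e \cap Z = \{v\}$, and \emph{free} if it is private to no vertex. At any vertex $u$, the edges of $B$ that are not private to $u$ have weight at most $2\delta$. Let $\bar g_v$ be the $x$-weighted mean of $g$ over the edges private to $v$, and let $\tilde g(e) = g(e) - \sum_{v \in e \cap Z} \bar g_v$. Then
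\begin{equation} \label{eq:split}
	\sum_{e \in B} x_e g(e) = \sum_{e \text{ free}} x_e \tilde g(e) + \sum_{v \in Z} \bar g_v.
\end{equation}
Put $k = \lceil 10/\gamma \rceil$ and $m = Ck^2 d$. In each of $m$ independent rounds, sample every free edge with probability $x_e$, and for every $v \in Z$ sample one private edge with probability proportional to its weight. Any set of edges is sampled with probability at most $\prod 2mx_e$.

\begin{claim}
With probability at least $0.9$, at most $k$ samples at any vertex $u$ are not private to $u$, and the sampled edges form a forest whose components have $\poly$ edges.
\end{claim}

\begin{proof}
The first statement fails with probability at most $n(4m\delta)^k$. Next we estimate the expected number of sampled paths, extending them one edge at a time. An extension contributes a factor at most $12m\delta$, unless the new edge is private to the vertex at which it is attached. In that case it contributes at most $6m$, and the next attaching vertex is not in $Z$. So the expected number of paths with $2k + 2$ edges is at most $\poly \cdot n\delta^k$. The last edge of a cycle is determined by two of its vertices, so the expected number of cycles with at most $2k + 2$ edges is at most $\poly \cdot x(B)K/n$. All three bounds are small. A component has maximum degree at most $m + k$ and diameter $O(k)$, so it has $\poly$ edges.
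\end{proof}

Apply Lemma~\ref{lem:hull}, with $\tau = 1/2k$, to the sums of $\tilde g$ over the free samples of the $m$ rounds. This gives weights $z$ on the sampled free edges with $\sum z_e \tilde g(e)$ within $100$ of the first sum in~\eqref{eq:split}. Their loads $z(v)$ are at most $1/2$. Apply the lemma again to the sums $\sum_{v \in Z} (1 - z(v))g(e_v)$, where $e_v$ is the private sample at $v$. This extends $z$ to the sampled private edges, so that the loads are $1$ on $Z$ and at most $1/2$ elsewhere. By~\eqref{eq:split}, the vector $\sum z_e g(e)$ is now within $200$ of $\sum_{e \in B} x_e g(e)$.

The incidence matrix of a forest is totally unimodular, so the fractional matching polytope of each component is integral. Among the fractional matchings of the sample with the same value of $\sum z_e g(e)$, take an extreme point. As in the Shapley--Folkman lemma, it is integral on all but at most $d + 1$ components. Discarding these components gives a matching $M_B$ that satisfies~\eqref{eq:pay}.

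For (b), fix $v$ and $\varphi$ with $\norm{\varphi}_\infty = 1$. The left side is at most the sum, over all samples $e$ and all $u \in e \setminus Z$, of $x_f\abs{\varphi(f)}/\ell_v$, where $f$ is the edge of $\cG$ through $u$ and $v$ if there is one. This is a sum of independent terms, each at most $4K/n$, with mean at most $8m\delta\,\E_v\abs{\varphi}$. It exceeds twice its mean by $n^{-1/2}$ with probability at most $\exp(-n^{1/3})$. Take a union bound over $v$ and over a $(1/n)$-net, of size at most $(3n)^d$, in the unit sphere of $\cF_1$. All the events that we need hold together with positive probability.
\end{proof}

Applying (b) to a constant function, and averaging (b) over $v$ with the help of~\eqref{eq:lev}, we obtain
\begin{equation} \label{eq:W}
	\Prb_v(f - v \text{ meets } W) \leq 2\theta, \qquad \E[\abs{\varphi(f)};\ f \text{ meets } W] \leq 2\theta\norm{\varphi}_1 \quad (\varphi \in \cF_1).
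\end{equation}
It remains to find a matching of $\cG - W$ with few holes. The loads of $x$ on $\cG - W$ are not close enough to $1$ for our purposes, and we correct this next.

\begin{lem} \label{lem:reweight}
There are weights $x'_e = (1 \pm \frac12)x_e$ on the edges of $\cG - W$ such that every load is $1 \pm n^{-1/2}$, and $\sum x'_e \varphi(e) = 0$ for all $\varphi \in \cF_0$.
\end{lem}

\begin{proof}
Let $w$ be an edge function on $\cG$. By~\eqref{eq:W} and the Hahn--Banach theorem, there is a function $w^*$ that vanishes on the edges meeting $W$, differs from $w$ by at most $3\theta\norm{w}_\infty$ on the other edges, and has $\E(w^*\varphi) = \E(w\varphi)$ for all $\varphi \in \cF_1$.

We define functions $w_j$, starting with $w_0 = 1^*$. They will vanish on the edges meeting $W$ and satisfy $\E(w_j\varphi) = \E\varphi$ on $\cF_1$. Let $r_j(v) = \one_{U_0}(v)/\ell_v - \E_v w_j$. This vanishes on $W$, and $\norm{r_0}_\infty \leq 6\theta$. While $\norm{w_j}_\infty \leq 2$, Lemma~\ref{lem:pay}(a) and~\eqref{eq:lev} show that the projection $\Pi r_j$ of $r_j$ onto $\cY$ has supremum norm at most $\poly/n$.

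The operator $L$ is invertible on $\cY^\perp$, so we may solve $Ly = r_j - \Pi r_j$ there. Writing $y = Ly - 2Py$, we see that $\norm{y}_\infty \leq \poly\,\norm{r_j}_\infty$. Put $w_{j+1} = w_j + (y^+)^*$, and note that $y^+$ is orthogonal to $\cF_1$. For $v \in U_0$, by~\eqref{eq:W}, the number $\E_v (y^+)^*$ is within $5\theta\norm{y^+}_\infty$ of $(Ly)(v)$. Therefore
\[
	\norm{r_{j+1}}_\infty \leq \poly/n + \poly\cdot\theta\norm{r_j}_\infty.
\]
Stop when $\norm{r_j}_\infty \leq n^{-1/2}$. Until then the norms at least halve at each step, so $\abs{w_j - 1} \leq \poly\cdot\theta$ on $\cG - W$. Take $x'_e = x_e w_j(e)$.
\end{proof}

Finally we construct our norm, using the basic step of the ellipsoid method~\cite{GLS}. Put $\alpha = 1/(2\sqrt{d})$.

\begin{lem} \label{lem:norm}
There are a set $Z^*$ of vertices of $\cG$ with $\pi(Z^*) \leq \Lambda^{-6}$, a set of \emph{allowed} edges of $\cG$, none of which meets $W \cup Z^*$, and a Euclidean norm $\norm{\cdot}$ on $\cF_0$, such that the following hold whenever $\norm{\varphi} = 1$.
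\begin{enumerate}
\item[(a)] $\abs{\varphi} \leq 1$ on the allowed edges, $\norm{\varphi}_1 \leq 2$, and $\norm{\varphi}_\infty \leq 8\Lambda$.
\item[(b)] With probability at least $\Lambda^{-10}$, a random edge is allowed and has $\abs{\varphi} \geq \alpha$.
\item[(c)] Let $f$ be a random edge, or a random edge through a given vertex outside $W \cup Z^*$. Then $f$ is allowed with probability at least $1 - 3\theta$, and $\E[\abs{\varphi(f)};\ f \text{ not allowed}] \leq 6\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
We maintain an edge set $O$, initially empty. Let $Z^*$ consist of the vertices $v$ with $\Prb_v(O) \geq \Lambda^{-3}$, and allow the edges outside $O$ that avoid $W \cup Z^*$. Start with the norm $4\Lambda\norm{\cdot}_2$. We keep the property that evaluation at an allowed edge has dual norm at most $1$.

Suppose that (b) fails for some $\varphi$. Add to $O$ the allowed edges on which $\abs{\varphi} \geq \alpha$, and replace the square of the dual norm of each functional $s$ by
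\[
	2s(\varphi)^2 + \Big(1 - \frac{1}{2d}\Big)\big(\norm{s}^2 - s(\varphi)^2\big).
\]
The property is preserved, and the volume of the unit ball in $\cF_0$ grows by a factor of at least $(2e^{-1/2})^{1/2} > 1.09$.

While $\Prb(O) \leq \Lambda^{-9}$ we have $\pi(Z^*) \leq \Lambda^{-6}$. Then~\eqref{eq:lev} and~\eqref{eq:W} show that the edges that are not allowed contribute at most $3\theta\norm{\varphi}_1$ to $\norm{\varphi}_1$. This gives (a), and (c) for a random edge. It also confines the unit ball to a dilate of the initial one by the factor $32\Lambda^2$. So the process stops within $Cd\log n$ steps, before $\Prb(O)$ reaches $\Lambda^{-9}$.

A random edge through $v \notin W \cup Z^*$ lies in $O$ or meets $Z^*$ with probability at most $2\Lambda^{-3}$. The rest of (c) follows from this, (a), \eqref{eq:W} and Lemma~\ref{lem:pay}(b).
\end{proof}

\section{Switchings} \label{switch}

The \emph{hole set} of a matching $M$ of $\cG - W$ is $U = U_0 \setminus V(M)$. Let $\psi_e$ be the functional on $\cF_0$ given by evaluation at $e$. In the dual norm, $\norm{\psi_e} \leq 8\Lambda$ for every edge, and $\norm{\psi_e} \leq 1$ if $e$ is allowed. The \emph{imbalance} of $U$ is
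\[
	s_U = -\sum_{e \in M} \psi_e.
\]
It depends only on $U$, since $s_U(y^+) = \sum_{v \in U} y(v) - \sum_{v \in U_0} y(v)$. Lemma~\ref{lem:norm}(b) gives $\norm{y^+} \leq 3\norm{y}_\infty/\alpha$ for $y \in \cY_0$. Together with Lemma~\ref{lem:pay}(a) and~\eqref{eq:lev}, this yields
\begin{equation} \label{eq:even}
	\Big|\sum_{v \in U} y(v)\Big| \leq \poly\,(1 + \norm{s_U})\norm{y}_\infty \qquad (y \in \cY,\ y \perp 1).
\end{equation}
Let $\lambda$ be a power of $K$ much larger than all the $\poly$ quantities so far, let $t = \lceil \lambda^{10} \rceil$, and define
\[
	\Gamma(U) = \abs{U} + \lambda\norm{s_U} + \Lambda^2\abs{U \cap Z^*}.
\]

\begin{defn}
An \emph{improving switching} for $U$ consists of a nonempty matching $S$ of $\cG - W$ with at most $\Lambda^{1/10}$ edges, to be \emph{removed}, and a multiset $S^+$ of edges of $\cG - W$, to be \emph{added}. We require that $\one_U + \sum_{f \in S} \one_f - \sum_{e \in S^+} \one_e$ is the indicator function of a set $U'$, and that $\Gamma(U') \leq \Gamma(U) - 1$. Here $s_{U'} = s_U + \sum_{f \in S} \psi_f - \sum_{e \in S^+} \psi_e$.
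\end{defn}

If $M$ has hole set $U$ and contains $S$, then $M - S + S^+$ is a matching with hole set $U'$. We will find $S$ inside a random matching. The next lemma supplies the required second moment estimate. Put $w_f = 200/x_f$.

\begin{lem} \label{lem:key}
Let $U$ be a hole set with $t^3 + \lambda^2 \leq \Gamma(U) \leq n^{1 - 1/2000}$. There is a random experiment which is \emph{good} with probability at least $\Lambda^{-11}$, and which when good outputs an improving switching $(S, S^+)$ for $U$. Moreover, if $S^*$ is the removed set of any fixed good outcome, then
\begin{equation} \label{eq:overlap}
	\E\Big[\prod_{f \in S \cap S^*} w_f;\ \text{good and } S \cap S^* \neq \emptyset\Big] \leq \frac{\Lambda^C}{n}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:perfect} from Lemma~\ref{lem:key}]
Let each $v \in U_0$ independently pick at most one edge of $\cG - W$, picking $e \ni v$ with probability $x'_e/2$. Let $R$ be the matching formed by the picks that meet no other pick. Changing one pick changes $R$ in at most $8$ edges.

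A matching $S$ lies in $R$ exactly when each of its edges is picked by one of its three vertices, the other two vertices pick nothing, and no vertex outside $V(S)$ picks an edge meeting $V(S)$. By linearity, the probabilities of these last picks sum to $3\abs{S}(1 \pm n^{-1/2}) + O(\abs{S}^2K/n)$. So for $\abs{S} \leq \Lambda$,
\begin{equation} \label{eq:R}
	\Prb(S \subseteq R) = (1 \pm n^{-1/3})\,q(S), \qquad q(S) = \prod_{f \in S} \kappa x'_f, \qquad \kappa = \frac{3}{8e^3}.
\end{equation}
Note that $1/(\kappa x'_f) \leq w_f$.

Fix $U$ as in Lemma~\ref{lem:key}. Following Bollob\'as~\cite{bollobas}, we consider a packing number: let $X_U$ be the largest number of pairwise edge-disjoint subsets of $R$, each of which is the removed set of an improving switching for $U$. Give each good outcome with $S \subseteq R$ a mass equal to its probability divided by $q(S)$. Let $A_1$ be the total mass. Let $A_2$ be the sum of the products of the masses over all ordered pairs of outcomes, equal or not, whose removed sets share an edge. The Motzkin--Straus inequality~\cite{MS} gives $A_1^2 \leq X_U A_2$. By~\eqref{eq:R} and Lemma~\ref{lem:key}, we have $\E A_1 \geq \Lambda^{-11}/2$ and $\E A_2 \leq 2\Lambda^C/n$. By Cauchy--Schwarz,
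\[
	\E X_U \geq (\E A_1)^2/\E A_2 \geq n\Lambda^{-C}.
\]
McDiarmid's inequality shows that $X_U \geq \frac12 \E X_U$ except with probability $\exp(-n\Lambda^{-C})$. There are at most $\exp(2n^{1 - 1/2000}\log n)$ choices of $U$. As $\gamma$ is small, with probability at least $0.9$ we have
\begin{equation} \label{eq:pack}
	X_U > \Lambda n^{1 - 1/2000} \qquad \text{for every } U \text{ as in Lemma~\ref{lem:key}}.
\end{equation}

Next we extend $R$. Let $(\varphi_i)$ be an Auerbach basis of $\cF_0$ in the supremum norm. By~\eqref{eq:R} and inclusion--exclusion, any $j \leq 3$ given vertices avoid $V(R)$ with probability $(1 - \kappa)^j + O(n^{-1/3})$. By Lemma~\ref{lem:reweight} and McDiarmid's inequality, we can fix $R$ satisfying~\eqref{eq:pack} and the following. All $x'$-loads in $\cG' = \cG - W - V(R)$ are $(1 - \kappa)^2 \pm n^{-1/4}$, and the sums $\sum_{f \in R} \varphi_i(f)$ and $\sum_{e \in \cG'} x'_e\varphi_i(e)$ are all $O(n^{3/4})$.

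Keep each edge of $\cG'$ independently with probability $x'_e n/2K$. By Chernoff's inequality, we may assume that the resulting $3$-graph has maximum degree $\Delta \geq n^{0.99}$ and minimum degree at least $(1 - n^{-1/5})\Delta$, and that each $\varphi_i$ sums to $O(\Delta n^{3/4})$ over its edges. Apply Theorem~\ref{thm:egj} to the functions $2$ and $2 + \varphi_i$, and add $R$ to the matching it provides. We obtain a matching $M \supseteq R$ of $\cG - W$ with at most $n^{1 - 1/1000}$ holes and with $\abs{\sum_{e \in M} \varphi_i(e)} \leq n^{1 - 1/1000}$ for all $i$. By Lemma~\ref{lem:norm}(a), its hole set has $\Gamma(U) \leq \Lambda^3 n^{1 - 1/1000} \leq n^{1 - 1/2000}$.

Now apply improving switchings for as long as $\Gamma(U) \geq t^3 + \lambda^2$. There are at most $n^{1 - 1/2000}$ steps, and each removes fewer than $\Lambda$ edges of $R$. So by~\eqref{eq:pack} a switching whose removed set lies in the current matching is always available. The final matching, together with $M_B$, misses only $\poly$ vertices of $\cH$.
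\end{proof}

\section{Random Switchings} \label{random}

In this section we prove Lemma~\ref{lem:key}. Write $s = s_U$. All random edges are drawn from $\cG$.

A \emph{hop} at a hole $v$ adds a random edge $vc_1c_2$ through $v$, and removes independent random edges through $c_1$ and through $c_2$. It replaces the hole $v$ by four new holes.

Given $S^*$, write $V^* = V(S^*)$. Say that a removed edge $f$ is \emph{copied} if $f \in S^*$. Since $S^*$ is a matching, a random edge $f$ through $c$ satisfies
\begin{equation} \label{eq:copy}
	\E[w_f;\ f \in S^*] \leq 300 \cdot \one_{V^*}(c).
\end{equation}
Consider an experiment that removes a bounded number of edges, each of them a random edge through a vertex whose law has density at most $K$. Summing over the first copied edge and using~\eqref{eq:copy}, we bound the left side of~\eqref{eq:overlap} by $CK\abs{V^*}/n$. This verifies~\eqref{eq:overlap} in the first two of the following three cases.

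\medskip
\noindent \emph{Case 1}. $U$ meets $Z^*$.

Perform a hop at a vertex of $U \cap Z^*$. Call it good if the two removed edges are disjoint and avoid $U \cup W \cup Z^*$. This has probability at least $1/2$, because their vertices have laws of density at most $K$. The change in $\Gamma$ is at most $3 + 24\Lambda\lambda - \Lambda^2 \leq -1$.

\medskip
\noindent \emph{Case 2}. $\norm{s} \geq \lambda$.

Choose $\varphi = y^+$ with $\norm{\varphi} = 1$ and $s(\varphi) = \norm{s}$, and put $\alpha' = \alpha/400d$. If a random edge is allowed and has $\varphi \leq -\alpha'$ with probability at least $\Lambda^{-10}/2$, the experiment is to remove a random edge. It is good if the edge is of this kind and avoids $U$.

Otherwise the negative part of $\varphi$ has mean at most $2\alpha'$, by Lemma~\ref{lem:norm}(c). As $\E\varphi = 0$, we get $\norm{\varphi}_1 \leq 4\alpha'$. Applying~\eqref{eq:flat} to $Ly$ gives $\abs{\E_v \varphi} \leq \alpha/100$ for every $v$. By Lemma~\ref{lem:norm}(a) and (c), a random edge through any $v \notin W \cup Z^*$ is therefore allowed and has $\varphi \leq \alpha/6$ with probability at least $\alpha/10$.

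In this situation we add a random edge $e$ and remove a random edge $f_i$ through each of its three vertices. The outcome is good if all four edges are allowed, $\varphi(e) \geq \alpha$, each $\varphi(f_i) \leq \alpha/6$, and the $f_i$ are disjoint from each other and from $U$. By Lemma~\ref{lem:norm}(b) this has probability at least
\[
	\tfrac12\Lambda^{-10}(\alpha/10)^3 - CK\abs{U}/n \geq \Lambda^{-11}.
\]

In both situations a good outcome changes $s$ by a functional $s'$ with $\norm{s'} \leq 4$ and $s'(\varphi) \leq -\alpha'$. Hence $\norm{s + s'} \leq \norm{s} - \alpha' + 8/\lambda$. The number of holes grows by at most $6$, so $\Gamma$ drops by at least $1$.

\medskip
\noindent \emph{Case 3}. $U \cap Z^* = \emptyset$, $\norm{s} < \lambda$, and consequently $\abs{U} \geq t^3$.

This case occupies the rest of the section. We will turn $t$ holes into $16t$ random ones, and then halve their number five times. Put $\varepsilon = 10^{-3}$. Below, \emph{likely} means with probability tending to $1$ as $\lambda$ grows. If two vertices $b, b'$ lie in an edge, we call its third vertex $c(b, b')$ their \emph{anchor}.

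\medskip
\noindent \emph{Trees}. Choose $t$ vertices of $U$ independently and uniformly. At each of them perform a hop, followed by a hop at each of the four new holes. We call these five hops a \emph{tree}, and its $16$ final holes \emph{particles}. Each particle is obtained from a uniform vertex of $U$ by four steps of $P$. If $(y_i)$ is an orthonormal eigenbasis of $P$, with eigenvalues $\xi_i$, then the density of a particle at $v$ is
\[
	\sum_i \xi_i^4\, y_i(v) \cdot \frac{1}{\abs{U}} \sum_{u \in U} y_i(u).
\]
The constant eigenfunction contributes $1$, and the rest of $\cY$ contributes at most $1/t$ by~\eqref{eq:even}. The other terms contribute at most $\eta^2 K$, because $\sum_i \xi_i^2 y_i(u)^2 \leq K$ for every $u$. So the density is $1 \pm \varepsilon$ everywhere.

Retain each particle with probability $1 - \varepsilon$ divided by its density. For each $j \leq 16$, look at the $j$th particles of the trees, and put the first $\lfloor (1 - 2\varepsilon)t \rfloor$ retained ones into a \emph{list} of level $0$. Abort if there are too few. Each list consists of independent vertices with law $\pi$, although different lists are dependent.

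We process the lists one at a time. A list $b_1, \dots, b_m$ of level less than $5$ undergoes a walk, and is then divided into gadgets. Particles that are not passed on remain as holes.

\medskip
\noindent \emph{Walks}. Choose $z$ uniformly from the ball of radius $t^{2/3}$ in the dual of $\cF_0$. Perform the following step $T = 2\lceil 100Km\log n \rceil$ times. Choose distinct positions $i, j$ uniformly. With probability $p(b_i, b_j)/K$ make a \emph{proposal}: let $e$ be the edge through $b_i$ and $b_j$, let $c$ be their anchor, and draw a random edge $f = cuu'$ through $c$. Accept if $z + \psi_f - \psi_e$ lies in the ball. In that case add $e$, remove $f$, give $z$ this new value, and replace $b_i, b_j$ by the new particles $u, u'$. We say that both positions \emph{move}, and call $u$ and $u'$ \emph{siblings}.

For given $i$ and $j$, the probability under $\pi^m$ of proposing the transition from $e$ to $f$ is proportional to $x_e x_f/\ell_c$, which is symmetric. Hence the product of $\pi^m$ and the uniform law on the ball is stationary. The purpose of $z$ is that the whole walk changes $s$ by the difference of its final and initial values, which has norm at most $2t^{2/3}$.

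\medskip
\noindent \emph{Gadgets}. An \emph{ideal gadget} consists of a random edge $u_1u_2u_3$, a random edge $f_i = u_ic_iu_i'$ through each $u_i$, and a random edge $e_i = c_ib_ib_i'$ through each $c_i$. If its six \emph{inputs} $b_i, b_i'$ are holes, we can remove $f_1, f_2, f_3$ and add $e_1, e_2, e_3$ and $u_1u_2u_3$. This replaces the inputs by three particles $u_1', u_2', u_3'$. Each of the seven edges has the law of a random edge.

Given the first edge, the pairs $(b_i, b_i')$ are independent, and each $c_i$ has density at most $K$. So we may apply Lemma~\ref{lem:select} three times: to join particles into pairs, to join first pairs to second pairs, and to attach third pairs. This selects $\lfloor (1 - \varepsilon)m/6 \rfloor$ disjoint sextuples from the list, whose joint law is within $O(1/m)$ of that of the inputs of independent ideal gadgets. Let $D$ be the density of the inputs of an ideal gadget relative to $\pi^6$. Abort if a selected sextuple has $D < t^{-2}$. Otherwise complete each sextuple to a gadget, using the conditional law given its inputs, and carry out the gadget. For $i = 1, 2, 3$, the particles $u_i'$ of these gadgets form a list of the next level.

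There are boundedly many lists. By induction on the level, when estimating the probability that something is likely, we may assume that each list is a sample from $\pi^m$ throughout its walk, and that its gadgets are independent and ideal.

\medskip
By a \emph{draw} we mean a tree, a proposal, or the completion of a gadget. It \emph{creates} the vertices that it chooses, apart from the root of a tree. There are at most $\Lambda^{1/100}$ draws and steps altogether.

A completion is determined by $(u_1, u_2, u_3)$. Since $D \geq t^{-2}$, its conditional probability is at most
\begin{equation} \label{eq:gadget}
	Ct^2n^5\, x_{u_1u_2u_3} \prod_{i=1}^3 x_{e_i}x_{f_i} \ \leq\ \frac{t^3}{n^2} \prod_{i=1}^3 \frac{nx_{f_i}}{K}.
\end{equation}
At most $n$ completions have a given value of $u_i$, or of $u_i'$. It follows that in every kind of draw,
\begin{equation} \label{eq:fresh}
	\text{a created vertex takes any given value with conditional probability} \leq t^3/n.
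\end{equation}

When a pair of siblings is used in a move or a gadget, the edge removed at their creation is added back, and we cancel the two. Let $S$ and $S^+$ consist of the remaining removed and added edges. When any other pair is used, we \emph{attach} its anchor to the later of the two draws that created the pair. The \emph{cluster} of a draw consists of the vertices that it creates and the anchors attached to it. Clusters have bounded size, because a particle is used at most once. The outcome is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] We do not abort, the roots of the trees are distinct, and all edges of trees, proposals and gadgets are allowed.
\item[(G2)] In each half of each walk, every position moves at least $10\log n$ times.
\item[(G3)] The members of all the clusters are distinct vertices outside $U$, and every edge of $\cG$ inside their union has two vertices in one cluster.
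\item[(G4)] The total change in $s$ has norm at most $t^{3/4}$.
\end{enumerate}

\begin{lem} \label{lem:good}
The outcome is likely to be good, and a good outcome is an improving switching.
\end{lem}

\begin{proof}
An ideal gadget has $D < t^{-2}$ with probability at most $t^{-2}$. Each edge in (G1) is either a random edge through a vertex of $U$, or has law at most $K$ times that of a random edge. So (G1) is likely, by Lemma~\ref{lem:norm}(c) and because $\abs{U} \geq t^3$.

For (G2), call position $i$ \emph{ready} if $\norm{z} \leq t^{2/3} - 2$ and $\sum_{j \neq i} p(b_i, b_j) \geq (m - 1)/2$. At any time the first condition, which does not depend on $i$, fails with probability at most $2dt^{-2/3}$. The second fails with probability at most $\exp(-(m - 1)/2K^2)$. By Markov's inequality it is likely that, in each half of the walk, every position is ready at least $T/4$ times. A ready position takes part in the next proposal with conditional probability at least $1/2Km$, and the proposal is accepted if its edges are allowed. Since $T/8Km \geq 25\log n$, Chernoff's inequality gives (G2).

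For (G3), the \emph{candidates} of a draw are the vertices it creates, together with the anchors $c(u, b)$ where $u$ is a particle that it creates and $b$ is a particle created earlier. These are known at the time of the draw, and they include its cluster. For fixed $b$ the map $u \mapsto c(u, b)$ is injective, so~\eqref{eq:fresh} holds for all candidates. There are at most $\Lambda^{1/10}$ candidates altogether. So it is likely that no candidate lies in $U$, equals a candidate of an earlier draw, or forms an edge with two such candidates.

It remains to exclude coincidences within one cluster. The vertices created by one tree, proposal or ideal gadget coincide with probability $O(K/n)$. Any other coincidence has the form $c(u, b) = v$ or $c(u, b) = c(u', b')$, where $u, u', v$ are created by the draw and $b, b'$ are different earlier particles. Given the draw, at most one $b$ satisfies the first equation, and at most $n$ pairs $(b, b')$ satisfy the second. For a move, the particles concerned all belong to the list just after the move, which is a sample from $\pi^m$. For a tree or a gadget, $b$ and $b'$ come from other trees, or from other gadgets of the same list, and these are independent of the draw. One particle of a tree or ideal gadget has density at most $K$, and two of its particles have joint density at most $K^2$. In every case the probability is at most $\poly/n$ for each draw or step, so (G3) is likely.

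For (G4), replace $\psi_e$ by $0$ when $e$ is not allowed, which changes nothing if (G1) holds. The effect on $s$ of a tree or ideal gadget then has norm at most $15$. We claim that its mean has norm $O(1/t)$. For a gadget this follows from Lemma~\ref{lem:norm}(c), since $\E\varphi = 0$ on $\cF_0$. Each edge of a tree is a random edge through a vertex obtained from a uniform vertex of $U$ by $k \leq 3$ steps of $P$. If $\varphi = y^+$ has norm $1$, the mean of $\varphi$ on this edge is the average of $P^kLy$ over $U$. Now $P^kLy \in \cY_0$ has supremum norm at most $2d$, so this average is at most $1/t$ in absolute value, by~\eqref{eq:even}. The edges that are not allowed contribute at most $6K\theta$. This proves the claim. By Chebyshev's inequality, it is likely that the trees, and the gadgets of each list, change $s$ by at most $t^{2/3}$. Each walk changes it by at most $2t^{2/3}$, and (G4) follows.

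Finally, suppose that the outcome is good. By (G1) and (G3), $S$ is a matching of $\cG - W$, and the new holes are distinct and lie outside $U \cup Z^*$. The lists of level $5$ contain at most $16t/2^5$ particles, and fewer than $0.1t$ particles were left behind. So $\abs{U'} \leq \abs{U} - t/3$, and $\Gamma$ drops by at least $t/3 - \lambda t^{3/4} \geq 1$.
\end{proof}

The walks have played no part in making the switching improving. They are needed for the following lemma, which completes the proof of Lemma~\ref{lem:key}.

\begin{lem} \label{lem:overlap}
Inequality~\eqref{eq:overlap} holds in Case 3.
\end{lem}

\begin{proof}
Fix $S^*$ and $V^*$. By (G3) for the outcome that produced $S^*$, and by linearity,
\begin{equation} \label{eq:sparse}
	\text{every } X \subseteq V^* \text{ contains at most } C\abs{X} \text{ pairs with anchor in } V^*.
\end{equation}
Indeed, each such pair lies in an edge that is determined by a vertex of $X$ and another vertex of its cluster.

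Run the experiment again. Stop if it aborts or if two particles in a list coincide, since the outcome is then not good. The \emph{weight} of a draw is the product of $w_f$ over its copied edges, where a rejected proposal has weight $1$. Let $\Omega$ be the product of all the weights. As $w_f \geq 1$, it is enough to bound the expectation of $\Omega$ over the good outcomes that have a copied edge.

A \emph{link} is a pair of particles in one list whose anchor is in $V^*$. A gadget is \emph{linked} if one of its three input pairs is a link. By the definition of a copied edge, only a tree, a move at a link or a linked gadget can have one. A new particle $u$ is \emph{hazardous} if $u \in V^*$, or if $c(u, b) \in V^*$ for some $b$ that lies in $V^*$ or is a particle created in an earlier draw. At any time at most $\Lambda^{1/3}$ vertices would be hazardous. An \emph{accident} is one of the following:
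\begin{itemize}
\item a tree with a copied edge or a hazardous particle;
\item a move that is not copied and creates a hazardous particle;
\item a gadget that is not linked and creates a hazardous particle.
\end{itemize}
By~\eqref{eq:fresh}, and for trees by the remark after~\eqref{eq:copy}, every draw satisfies
\begin{equation} \label{eq:acc}
	\E[\text{weight};\ \text{accident} \mid \text{past}] \leq \Lambda^{1/2}/n.
\end{equation}
Let $a$ denote the number of accidents so far. A particle is \emph{unlucky} if it was created by an accident or by a linked gadget. It is \emph{active} if it is unlucky or was created by a move at a link. A link is \emph{ordinary} if it contains no unlucky particle.

\begin{claim}
Both particles of an ordinary link are active. The total number of unlucky particles, the number of linked gadgets, and the numbers of active particles and of ordinary links in the current list, are all at most $Ca$.
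\end{claim}

\begin{proof}
A link formed by siblings was created by a move at a link. Consider any other ordinary link. A particle that is not unlucky was either created by a copied move or was not hazardous. The later particle of the link was hazardous, so it comes from a copied move and lies in $V^*$. Then the earlier one was hazardous too, and the same applies to it. This proves the first statement. With~\eqref{eq:sparse}, it also shows that the number of ordinary links is at most $C$ times the number of active particles.

A position can become active only by receiving an unlucky particle, or by moving together with one. Each unlucky particle moves at most once. So the number of active particles in a list is at most twice the number of unlucky particles that it has contained. Each linked gadget has an active input. The bounds follow by induction on the level.
\end{proof}

We now define a random variable $X$, which is $0$ if we stop early. Otherwise it is the product of $\Omega$ and the following factors:
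\begin{itemize}
\item $n/\Lambda$ for each accident;
\item Euler's number $e$ for each move at an ordinary link;
\item $1/\Lambda$ for each copied move at a link that is not ordinary;
\item $1/\Lambda$ for each linked gadget, and a further $1/n$ if it has three links;
\item $(1 + C_1a/m^2)^{-1}$ for each step of a walk, where $C_1$ is a large constant, $m$ is the length of the list, and $a$ is taken before the step.
\end{itemize}
We check that each tree, step or gadget multiplies $X$ by a factor of conditional mean at most $1 + \Lambda^{-1/3}$. For trees and for gadgets that are not linked this is~\eqref{eq:acc}. A step of a walk chooses an ordinary link with probability at most $Ca/m^2$, by the claim, so the bound follows from~\eqref{eq:copy} and~\eqref{eq:acc}. In a linked gadget, there are $O(n^{\max(2 - k, 0)})$ completions in which exactly $k$ of the edges $f_i$ are copied. By~\eqref{eq:gadget}, their contribution to the expected weight is $O(t^3)$ for $k \leq 2$, and $O(t^3n)$ for $k = 3$. The last possibility requires three links. This completes the check, and so $\E X \leq 2$.

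Consider a good outcome with a copied edge, and let $a$ be the final number of accidents. By the claim, $a \geq 1$. Let $g$ be the number of gadgets with three links, and let $h\log n$ be the number of moves at ordinary links. Every list has $m \geq t/10^4$, so the product of the factors of the last type is at least $\exp(-CaK\log n/t) \geq \Lambda^{-a}$. Using the claim again, we obtain
\begin{equation} \label{eq:omega}
	\Omega \leq X\,\Lambda^{Ca}\,n^{g - a - h}.
\end{equation}

To bound $g$, consider the end of a walk. Give value $2$ to each unlucky particle and value $1$ to each other active particle. Then every link has value at least $2$. By (G2), all unlucky particles present during the second half of the walk were created by accidents in this walk.

Take an active particle that is not unlucky, and follow the moves of its position backwards through the second half, for as long as they are moves at ordinary links. The particles entering such a move are active and not unlucky, so the preceding move of the position is again at a link. Thus there are two possibilities. We may reach a move that uses up an unlucky particle, in which case we charge the value $1$ to that particle. Otherwise the position has made at least $10\log n$ moves at ordinary links.

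Each unlucky particle accounts for value at most $2$, whether or not it survives, and an accident in a walk creates two of them. A move involves two positions. Summing over all the walks gives $6g \leq 4a + h/5$. Hence $a + h - g \geq a/3$. We also have $a + h - g \geq 1$: this is immediate if $h \geq 1$, and if $h < 1$ then the integer $g$ is less than $a$. As $\gamma$ is small, \eqref{eq:omega} now gives
\[
	\Omega \leq X\,\Lambda^{Ca}\,n^{-\max(1,\, a/3)} \leq X\Lambda^{3C}/n.
\]
Taking expectations proves the lemma.
\end{proof}

\section{Limits on Improvement} \label{last}

Two known constructions show that neither the dependence on $n/r$ nor the assumption of linearity can be dropped from Theorem~\ref{main}.

For even $r$, the addition table of $\mathbb{Z}_r$ has no transversal. A disjoint union of copies of the corresponding $3$-graph is linear and $r$-regular. If it has $n$ vertices in total, then every matching misses at least $n/r$ of them. Thus the exponent $C_0$ is at least $1$, and Conjecture~\ref{conj:akz} would be sharp.

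The second construction is adapted in~\cite{CCHMP} from~\cite{AK}. Again let $r$ be even. Take $r$ disjoint triples, each with one vertex in each class, and $r/2$ further vertices in each class. Form an edge from any two vertices of a triple and any of the further vertices in the remaining class. This tripartite $3$-graph is simple and $r$-regular, and has $3r/2$ vertices in each class. A matching uses each triple at most once, so it misses at least a third of the vertices.

We expect the first construction to give the true order of the defect, in every range of $r$. The following would be a natural next step towards Conjecture~\ref{conj:akz}.

\begin{conj}
Theorem~\ref{main2} holds with $O(K)$ in place of $K^{C_0}$.
\end{conj}

Such a result for sparse $3$-graphs would need a local version of our argument, since we control the imbalance and the overlaps globally. It would also be interesting to allow one of the three pairs of classes to have large codegrees. Chakraborti, Christoph, Hunter, Montgomery and Petrov~\cite{CCHMP} have conjectured that every equi-$n$-square has a partial transversal of size $n - O(\sqrt{n})$, and a proof of this would have to handle large codegrees without losing a logarithmic factor.

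\end{document}
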